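\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,mathtools,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbf{S}^2}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\arcosh}{arcosh}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theoremintro}{Theorem}
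\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{propositionintro}[theoremintro]{Proposition}
\newtheorem{corollaryintro}[theoremintro]{Corollary}

\title[Intrinsic monotonicity of the mean width]
{Intrinsic monotonicity of the mean width and minimality of the Gauss map of convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52A15, 53C45, 52A39, 53C21}
\keywords{Convex surfaces, Total mean curvature, Short maps, Weyl problem}

\begin{document}

\begin{abstract}
We prove that a homeomorphism between two closed convex surfaces of $\R^3$ which shortens intrinsic distances cannot increase the mean width, or equivalently the total mean curvature. No regularity is assumed. To this end we show that the Gauss map of an ovaloid minimizes the integral of the sum of the singular values among diffeomorphisms with the same Jacobian. We also deduce the optimal constant in Gromov's bi-Lipschitz bound for the total mean curvature of mean-convex fill-ins of non-negatively curved two-spheres.
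\end{abstract}

\maketitle

\section{Introduction}

The size of a convex body $\K\subset\R^3$ is measured by three classical quantities: its volume, the area of its boundary, and its \emph{mean width} $w(\K)$, the average distance between two parallel supporting planes. The number $4\pi w(\K)$ is the \emph{total mean curvature} of $\partial\K$. It equals the integral of the sum of the principal curvatures if $\partial\K$ is smooth, and the sum of the edge lengths weighted by the exterior dihedral angles if $\K$ is a polytope.

By the rigidity theorems of Cauchy, Cohn-Vossen and Pogorelov, these three quantities are functions of the intrinsic metric of $\partial\K$. Except for the area, these functions are very implicit, since evaluating them requires solving an isometric embedding problem. We show in this paper that \emph{the mean width is an increasing function of the intrinsic metric} (Theorem \ref{thm-monotone}). This follows from two inequalities going in opposite directions, one for metrics sharing their conformal class (Proposition \ref{prop-conformal}), and one for metrics sharing their curvature form (Theorem \ref{thm-gauss}).

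\subsection{Shrinking a convex surface}\label{subsection-shrinking}
A map is \emph{short} if it is $1$-Lipschitz. Following Pak \cite{Pak}, a surface $\partial\K'$ is \emph{submetric} to $\partial\K$ if there is a homeomorphism $\partial\K\to\partial\K'$ which is short for the intrinsic metrics. The area is obviously monotone for this relation. The volume is not: building on work of Bleecker \cite{Ble}, Pak showed that any convex polyhedral surface has a convex submetric surface enclosing a larger volume. This leaves the third quantity: \emph{can the mean width increase when a convex surface is shrunk to another convex surface?}

Two partial answers are known. A map which is short for the \emph{Euclidean} distances does not increase the mean width of the convex hull, by theorems of Sudakov \cite{Sud} and Alexander \cite{Ale}. Intrinsically short maps may however pull points apart in space, as they must when the volume increases. Secondly, the first variation formula \eqref{eq-variation}, which underlies the invariance of the total mean curvature under bending \cite{Ale,AR}, shows that it increases along any increasing \emph{path} of positively curved metrics. Monotonicity along paths is also used for fill-ins by Shi, Wang and Wei \cite{SWW}. But two comparable metrics of positive curvature do not come with such a path. The curvature of their linear interpolation contains a term without sign, quadratic in the difference of the two connections. To our knowledge the question was open even for smooth surfaces.

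\subsection{Total mean curvature within a conformal class}
Let $S$ be an oriented two-sphere. For a smooth metric $g$ on $S$ of Gauss curvature $K_g>0$, we denote by $M(g)$ the total mean curvature of its isometric embedding in $\R^3$. Shi and Tam \cite{ST} proved that $M(g)$ bounds the total mean curvature of any mean-convex fill-in of $(S,g)$ of non-negative scalar curvature. We first extend their inequality to fill-ins whose boundary is only conformal to $g$.

\begin{propositionintro}\label{prop-conformal}
Let $\Omega$ be a compact connected oriented Riemannian three-manifold of non-negative scalar curvature, with boundary $S$. Let $k$ be the induced metric on $S$, and assume that its mean curvature $H$ is positive. If $\lambda$ is a smooth positive function such that $g=\lambda^2k$ has positive curvature, then
\[
\int_S\lambda H\,dA_k\leq M(g).
\]
\end{propositionintro}

The proof adds a conformal change to that of Shi and Tam. Conformal changes of the boundary metric were previously exploited by Hijazi and Montiel \cite{HM} in a spinorial inequality of the same kind.

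\subsection{Monotonicity of the mean width}
Convex bodies are compact with non-empty interior. A continuous surjection is \emph{monotone} if the preimage of every point is connected. Homeomorphisms are monotone, and so is the nearest-point projection between the boundaries of two nested convex bodies. Our main result answers the question of Paragraph \ref{subsection-shrinking}.

\begin{theoremintro}\label{thm-monotone}
Let $\K$ and $\K'$ be convex bodies of $\R^3$. If there is a homeomorphism, or more generally a monotone map, from $\partial\K$ onto $\partial\K'$ which is short for the intrinsic metrics, then
\[
w(\K')\leq w(\K).
\]
For smooth metrics $g'\leq g$ of positive curvature on $S$, we have $M(g')\leq M(g)$ with equality only if $g'=g$.
\end{theoremintro}

Gromov conjectured that a fill-in of non-negative scalar curvature whose boundary is $L$-bi-Lipschitz to the unit sphere has total mean curvature at most $C(L)$ times that of the unit sphere, with $C(L)\to1$ as $L\to1$ (see \cite[Conjecture 1.2]{SWW}). Shi, Wang and Wei proved this in dimension three for boundaries of non-negative Gauss curvature and positive mean curvature. Theorem \ref{thm-monotone} gives in this setting the value $C(L)=L$, which is attained by Euclidean balls and only needs one of the two Lipschitz bounds.

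\begin{corollaryintro}\label{cor-fillin}
Let $\Omega$, $k$ and $H$ be as in Proposition \ref{prop-conformal}, with $K_k\geq0$. If there is an $L$-Lipschitz homeomorphism from the boundary of a convex body $\K$ onto $(S,k)$, then $\int_SH\,dA_k\leq4\pi L\,w(\K)$. In particular $\int_SH\,dA_k\leq8\pi L$ when $\K$ is the unit ball.
\end{corollaryintro}

\subsection{Minimality of the Gauss map}
We write $A(g)$ for the area of $g$, and $\mu_g=K_g\,dA_g$ for its \emph{curvature form}. The \emph{mixed area} of two metrics is
\[
\A(g,h)\coloneqq\frac12\int_S(\sigma_1+\sigma_2)\,dA_g,
\]
where $\sigma_1,\sigma_2$ are the singular values of the identity from $(S,g)$ to $(S,h)$. We define two scale-invariant non-negative numbers $r(g)$ and $\rho(g,h)$ by
\[
\cosh r(g)=\frac{M(g)}{\sqrt{16\pi A(g)}},\qquad
\cosh\rho(g,h)=\frac{\A(g,h)}{\sqrt{A(g)A(h)}}.
\]
The first ratio is at least $1$ by Minkowski's inequality, and equals $1$ for round metrics. We will see that the second one is at least $1$ when $\mu_g=\mu_h>0$.

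\begin{theoremintro}\label{thm-gauss}
If two smooth metrics $g$ and $h$ of positive curvature on $S$ have the same curvature form, then
\[
\abs{r(g)-r(h)}\leq\rho(g,h).
\]
In particular, any diffeomorphism $N$ from $(S,g)$ to the unit sphere $\Sp$ whose Jacobian is $K_g$ satisfies
\[
\int_S\big(\sigma_1(dN)+\sigma_2(dN)\big)\,dA_g\geq M(g),
\]
and equality holds for the Gauss map.
\end{theoremintro}

The second statement expresses $M(g)$ without reference to any embedding.

\subsection{Methods and perspectives}
Proposition \ref{prop-conformal} and Theorem \ref{thm-gauss} combine into the formula
\begin{equation}\label{eq-maxmin}
M(g)=2\,\max_{\mu}\ \inf\big\{\A(g,h)\ \big|\ K_h=1,\ dA_h=\mu\big\},
\end{equation}
where $\mu$ runs over the smooth positive two-forms of integral $4\pi$. The right-hand side is visibly increasing in $g$.

The proof of Theorem \ref{thm-gauss} is of a Lorentzian nature. Metrics with a given curvature form are described by an open cone in a complex vector space, on which the area is a Hermitian form with a single positive direction. This is the smooth analogue of the form used by Thurston \cite{Thu} for flat cone metrics, whose relation to mixed areas is studied by Fillastre and Izmestiev \cite{FI}. We observe that $r$ is $1$-Lipschitz for the associated hyperbolic metric, and we construct paths from $g$ to $h$ of length at most $\rho(g,h)+o(1)$. Straight segments do not work, as they may leave the cone. In negative curvature, the functional $\A$ was studied by Trapani and Valli \cite{TV} and by Bonsante, Mondello and Schlenker \cite{BMS}.

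Our arguments are two-dimensional, and we do not know the analogue of Theorem \ref{thm-monotone} in $\R^n$ for $n\geq4$. Nor do we know whether it holds for all short maps of non-zero degree.

\subsection{Organization of the paper}
Section \ref{section-background} collects the results that we quote. Proposition \ref{prop-conformal} is proved in Section \ref{section-conformal} and Theorem \ref{thm-gauss} in Section \ref{section-gauss}. Section \ref{section-monotone} contains the proofs of Theorem \ref{thm-monotone} and Corollary \ref{cor-fillin}.

\section{Convex surfaces and their total mean curvature}\label{section-background}
Metrics are smooth unless otherwise stated, and the mean curvature is the sum of the principal curvatures.

\subsection{The Weyl embedding}
A metric $g$ of positive curvature on $S$ is induced by an embedding onto an ovaloid of $\R^3$, unique up to isometries, which can be chosen to depend smoothly on parameters \cite{Nir}. Its shape operator $B$ is symmetric and positive, and satisfies the Gauss and Codazzi equations $\det B=K_g$ and $d^{\nabla}B=0$. We write $H_g=\tr B$. The third fundamental form $\III_g=g(B\cdot,B\cdot)$ has curvature $1$ and area form $\mu_g$. We have $M(g)=4\pi w(\K)$ if the ovaloid bounds $\K$ \cite{Sch}.

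Along a smooth path of positively curved metrics with $\dot g=g(Z\cdot,\cdot)+g(\cdot,Z\cdot)$ for a field $Z$ of endomorphisms, the first variation of $M$ is
\begin{equation}\label{eq-variation}
\dot M=\int_S\big(\tr B\,\tr Z-\tr(BZ)\big)\,dA_g
\end{equation}
(see for instance \cite[\S 6.1]{WY}).

\subsection{Curvature forms and mixed areas}\label{subsection-mixed}
The curvature form of $e^{2u}g$ is $\mu_g-\Delta_gu\,dA_g$. Hence any smooth two-form of integral $4\pi$ is the curvature form of a metric conformal to $g$, which is unique up to a constant factor.

The mixed area is symmetric, because $dA_h=\sigma_1\sigma_2\,dA_g$. Writing $g=h(G\cdot,\cdot)$, we thus have
\[
\A(g,h)=\frac12\int_S\big(\tr G+2\sqrt{\det G}\big)^{1/2}\,dA_h .
\]
This formula makes sense for any bounded measurable non-negative $g$, and shows that $\A(g,h)$ is strictly increasing in $g$. Note also that
\begin{equation}\label{eq-mixedconformal}
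2\A(\lambda^2k,\III_k)=\int_S\lambda H_k\,dA_k
\end{equation}
for any positively curved metric $k$ and any positive function $\lambda$.

\subsection{Asymptotically flat extensions}
The boundary of a compact manifold is endowed with its outward normal $n$, and that of an asymptotically flat end with the normal $n$ pointing into the end.

\begin{theorem}[{\cite[Theorem 2.1 and Lemma 4.2]{ST}}]\label{thm-extension}
Let $g$ be a metric of positive curvature and $\hat H$ a smooth positive function on $S$. There is a scalar-flat and asymptotically flat metric on $E=S\times[0,\infty)$, for which $\partial E$ has induced metric $g$ and mean curvature $\hat H$, and whose ADM mass $m$ satisfies
\[
c_0\,m\leq M(g)-\int_S\hat H\,dA_g
\]
for a universal constant $c_0>0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{ST}, \cite[Theorem 1]{Mia}}]\label{thm-mass}
Let $\Omega$ be a compact oriented three-manifold of non-negative scalar curvature, and $E$ a scalar-flat and asymptotically flat three-manifold. If $\partial\Omega$ and $\partial E$ are identified by an isometry preserving the mean curvature, then the ADM mass of $E$ is non-negative.
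\end{theorem}

\subsection{Approximation of monotone maps}
Non-smooth maps will be handled with the following special case of a theorem of Iwaniec and Onninen.

\begin{theorem}[\cite{IO}]\label{thm-approximation}
A monotone Lipschitz map between two smooth Riemannian two-spheres is a limit of diffeomorphisms, uniformly and strongly in $W^{1,p}$, for any given $p\in(1,\infty)$.
\end{theorem}

\section{Metrics with a common conformal class}\label{section-conformal}

\begin{proof}[Proof of Proposition \ref{prop-conformal}]
Let $\hat H=H/\lambda$, so that $\hat H\,dA_g=\lambda H\,dA_k$. Let $E$ be the extension of $(g,\hat H)$ given by Theorem \ref{thm-extension}. It suffices to prove that its mass $m$ is non-negative. We look for positive harmonic functions $\varphi$ on $\Omega$ and $\psi$ on $E$, with $\psi\to1$ at infinity, such that
\begin{equation}\label{eq-transmission}
\varphi=\sqrt\lambda\,\psi
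\quad\text{and}\quad
\sqrt\lambda\,\partial_n\varphi\,dA_k=\partial_n\psi\,dA_g
\quad\text{on }S.
\end{equation}

For $f\in C^\infty(S)$, let $\varphi_f$ be the harmonic extension of $\sqrt\lambda f$ to $\Omega$, and $\psi_f$ the harmonic extension of $f$ to $E$ which tends to $0$ at infinity. Define $Df$ by
\[
(Df)\,dA_g=\sqrt\lambda\,\partial_n\varphi_f\,dA_k-\partial_n\psi_f\,dA_g .
\]
Up to positive weights, $D$ is the sum of two Dirichlet-to-Neumann operators. It is therefore elliptic of order one. It is self-adjoint, and
\[
\int_Sf\,Df\,dA_g=\int_\Omega\abs{d\varphi_f}^2+\int_E\abs{d\psi_f}^2
\]
is positive for $f\neq0$. Hence $D$ is invertible on $C^\infty(S)$. The function $\psi_\infty=1-\psi_1$ is harmonic, vanishes on $S$ and tends to $1$. If $Df=\partial_n\psi_\infty$, then $\varphi=\varphi_f$ and $\psi=\psi_f+\psi_\infty$ solve \eqref{eq-transmission}.

This pair is the unique minimizer of $\int_\Omega\abs{d\varphi}^2+\int_E\abs{d\psi}^2$ under the constraints $\varphi=\sqrt\lambda\psi$ on $S$ and $\psi\to1$, since it solves the Euler--Lagrange equations of this strictly convex problem. The pair $(\abs\varphi,\abs\psi)$ is another minimizer, so $\varphi,\psi\geq0$. At a zero of $f$ we would have $\partial_n\varphi\leq0$, and $\partial_n\psi>0$ by Hopf's lemma, contradicting \eqref{eq-transmission}. Thus $f$, $\varphi$ and $\psi$ are positive.

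We now multiply the metrics of $\Omega$ and $E$ by $\varphi^4$ and $\psi^4$. The conformal factors being harmonic, the scalar curvature remains non-negative on $\Omega$ and zero on $E$. The boundary metrics become $\varphi^4k=\psi^4g$. The products of the new mean curvatures by the new area form are
\[
(H\varphi^2+4\varphi\,\partial_n\varphi)\,dA_k
\quad\text{and}\quad
(\hat H\psi^2+4\psi\,\partial_n\psi)\,dA_g,
\]
and they agree by \eqref{eq-transmission}. At infinity we have the standard expansion $\psi=1+c/\abs x+O(\abs x^{-3/2})$, which may be differentiated, and the new mass is $m+2c$ \cite{Bar}. Theorem \ref{thm-mass} gives $m+2c\geq0$. Finally, the boundary terms on $S$ cancel in Green's formula, which reads
\[
\int_\Omega\abs{d\varphi}^2+\int_E\abs{d\psi}^2=-4\pi c .
\]
Therefore $c\leq0$ and $m\geq0$.
\end{proof}

\section{Metrics with a common curvature form}\label{section-gauss}
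We fix in this section a metric $h$ of positive curvature, and write $\mu=\mu_h$. Since $r$, $\rho$ and $\mu$ are scale-invariant, we assume that $A(h)=1$. Unless another area form is indicated, integrals of functions and $L^2$-norms $\norm\cdot$ are taken for $dA_h$.

\subsection{Closed coframes and the area form}
The metric $h$ and its Levi-Civita connection $\nabla$ make $TS$ a Hermitian line bundle with a unitary connection of curvature $-i\mu$. A $TS$-valued one-form $\alpha$ is a field of real endomorphisms. It splits as $\alpha=a\id+b$, where $a$ is a complex function and $b$ is complex antilinear, and we write $\alpha=(a,b)$. Denoting by $\abs b$ the operator norm, we have $\det\alpha=\abs a^2-\abs b^2$. The \emph{area form} is the Hermitian form
\[
\ps\alpha{\alpha'}\coloneqq\frac i2\int_S\alpha\wedge\overline{\alpha'},
\qquad\text{for which}\quad
\ps\alpha\alpha=\int_S\det\alpha=\norm a^2-\norm b^2 .
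\]
Let $\Z$ be the complex vector space of smooth forms $\alpha$ with $d^\nabla\alpha=0$. It contains $\id=(1,0)$ since $\nabla$ has no torsion, and $\ps\alpha\id=\int a$.

\begin{lemma}\label{lemma-signature}
If $\xi\in\Z$ and $\ps\xi\xi>0$, then the area form is non-positive on the orthogonal of $\xi$ in $\Z$. Consequently
\begin{equation}\label{eq-reverse}
\abs{\ps\zeta\xi}^2\geq\ps\zeta\zeta\ps\xi\xi\quad\text{for all }\zeta\in\Z .
\end{equation}
\end{lemma}

\begin{proof}
For a vector field $X$ and for $\zeta\in\Z$, Stokes' formula applied to the one-forms $X\overline\zeta$ and $X\overline{\nabla X}$ gives
\[
\ps{\nabla X}\zeta=0
\quad\text{and}\quad
\ps{\nabla X}{\nabla X}=\frac12\int_S\abs X^2\mu\geq0 .
\]
Let $\zeta=(a,b)\in\Z$ be orthogonal to $\id$. Since $\int a=0$, there are real functions with $\Delta(f_1+if_2)=2a$. For $X=\grad f_1+i\grad f_2$, the form $\zeta-\nabla X$ is antilinear. Hence
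\[
0\geq\ps{\zeta-\nabla X}{\zeta-\nabla X}=\ps\zeta\zeta+\ps{\nabla X}{\nabla X}\geq\ps\zeta\zeta .
\]
The area form is thus non-positive on a hyperplane of $\Z$, and is positive definite on no complex plane. This proves the first claim. Applying it to the orthogonal projection of $\zeta$ gives \eqref{eq-reverse}.
\end{proof}

\begin{definition}
A \emph{closed coframe} is an element $\xi\in\Z$ with $\det\xi>0$ everywhere. Its metric is $g_\xi=h(\xi\cdot,\xi\cdot)$.
\end{definition}

The connection $\xi^{-1}\nabla\xi$ preserves $g_\xi$ and has no torsion. It is thus the Levi-Civita connection of $g_\xi$, and $g_\xi$ has curvature form $\mu$. The singular values of $\xi=(a,b)$ are $\abs a\pm\abs b$, so that
\begin{equation}\label{eq-areas}
A(g_\xi)=\ps\xi\xi
\quad\text{and}\quad
\A(g_\xi,h)=\int_S\abs a\geq\abs{\ps\xi\id}\geq\sqrt{A(g_\xi)}
\end{equation}
by \eqref{eq-reverse}. In particular $\rho(g_\xi,h)$ is well defined.

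Given a smooth path $\xi$ of closed coframes, we write $A=\ps\xi\xi$ and $\alpha^\perp=\alpha-\ps\alpha\xi\,\xi/A$ for any form $\alpha$, closed or not. By Lemma \ref{lemma-signature} we can define the \emph{speed} $v\geq0$ of the path by
\[
Av^2=-\ps{\dot\xi^\perp}{\dot\xi^\perp},
\]
and its \emph{length} as $\int v\,dt$.

\begin{lemma}\label{lemma-lipschitz}
The values of $r(g_\xi)$ at the two ends of a path of closed coframes differ by at most its length.
\end{lemma}

\begin{proof}
Let $B$ be the shape operator of $g_\xi$, and $\gamma=\xi\circ B$. The Codazzi equation says that $\gamma\in\Z$, and the Gauss equation gives $\ps\gamma\gamma=4\pi$. Polarizing the determinant, we get
\[
2\Rea\ps{\xi\circ Z}\gamma=\int_S\big(\tr B\,\tr Z-\tr(BZ)\big)\,dA_{g_\xi}
\]
for any field $Z$ of endomorphisms. We apply this to $Z=\id$, to the rotation $Z=\xi^{-1}i\,\xi$ by a right angle for $g_\xi$ (for which the integrand vanishes), and to $Z=\xi^{-1}\dot\xi$. With \eqref{eq-variation}, this yields
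\[
M=2\ps\xi\gamma
\quad\text{and}\quad
\dot M=2\Rea\ps{\dot\xi}\gamma .
\]
Hence $\cosh r=\ps\xi\gamma/\sqrt{4\pi A}$ and $\ps{\gamma^\perp}{\gamma^\perp}=-4\pi\sinh^2r$. Differentiating, and using the Cauchy--Schwarz inequality on the orthogonal of $\xi$ in $\Z$, we obtain
\[
\Big\lvert\frac d{dt}\cosh r\Big\rvert=\frac{\abs{\Rea\ps{\dot\xi^\perp}{\gamma^\perp}}}{\sqrt{4\pi A}}\leq v\sinh r .
\]
For any $\varepsilon>0$, the derivative of $\arcosh(\cosh r+\varepsilon)$ is thus at most $v$ in absolute value. We integrate and let $\varepsilon\to0$.
\end{proof}

\subsection{Beltrami coordinates}
A \emph{Beltrami coefficient} is a smooth field $\nu$ of antilinear endomorphisms with $\abs\nu<1$. Every metric on $S$ is conformal to the pullback $h_\nu$ of $h$ by the endomorphism $\id+\nu$, for a unique such $\nu$.

\begin{lemma}\label{lemma-beltrami}
For each Beltrami coefficient $\nu$, there is a unique $\xi_\nu=(a_\nu,a_\nu\nu)\in\Z$ with $\int a_\nu=1$. It is a closed coframe and depends smoothly on parameters. Every metric of curvature form $\mu$ is a constant multiple of some $g_{\xi_\nu}$. If $\abs\nu\leq\kappa<1$, then
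\begin{equation}\label{eq-apriori}
\norm p\leq\frac{\norm{q-p\nu}}{1-\kappa}
\quad\text{for all }(p,q)\in\Z\text{ with }\int p=0 .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lemma-signature} gives $\norm p\leq\norm q\leq\kappa\norm p+\norm{q-p\nu}$. This proves \eqref{eq-apriori} and the uniqueness. Choose $u$ such that $e^{2u}h_\nu$ has curvature form $\mu$. The Levi-Civita connection of this metric and the pullback of $\nabla$ by $e^u(\id+\nu)$ are unitary connections with the same curvature. They differ by an imaginary closed one-form, which is exact since $S$ is a sphere. Hence $e^{u+i\theta}(\id+\nu)$ is a closed coframe for some real function $\theta$. We obtain $\xi_\nu$ by dividing it by $\int e^{u+i\theta}$, which is non-zero by \eqref{eq-areas}. All these steps are smooth in parameters. The claim on metrics follows from the uniqueness recalled in Paragraph \ref{subsection-mixed}.
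\end{proof}

From now on we fix $\kappa\in(0,1)$ and consider coefficients with $\abs\nu\leq\kappa$. The letter $C$ denotes constants depending only on $\kappa$. Applying \eqref{eq-apriori} to $\xi_\nu-\xi_{\nu'}$, and noting that $\xi_0=\id$, we find
\begin{equation}\label{eq-estimates}
\norm{a_\nu-a_{\nu'}}\leq\frac{\norm{a_{\nu'}(\nu-\nu')}}{1-\kappa},
\qquad
\norm{a_\nu-1}\leq\frac{\norm\nu}{1-\kappa},
\qquad
\norm{a_\nu}\leq\frac1{1-\kappa}.
\end{equation}
Since $\norm{a_\nu}\geq1$, we also have $\ps{\xi_\nu}{\xi_\nu}\geq1-\kappa^2$. The next lemma says that $a_\nu$ is seldom small. We borrow the harmonicity argument from Astala's work on area distortion \cite{Ast}.

\begin{lemma}\label{lemma-small}
For $\delta\in(0,1)$, the set $\{\abs{a_\nu}<\delta\}$ has area at most $C/\log(1/\delta)$.
\end{lemma}

\begin{proof}
Consider $\xi_{z\nu}$ for $z\in\C$ with $\abs z<1/\kappa$. Its derivative with respect to $\bar z$ is an element of $\Z$ of the form $(p,pz\nu)$ with $\int p=0$, and vanishes by \eqref{eq-apriori}. For each $x\in S$, the function $z\mapsto a_{z\nu}(x)$ is thus holomorphic and nowhere zero. Hence $U(z)=\log\abs{a_{z\nu}(x)}$ is harmonic, with $U(0)=0$. Its positive and negative parts $U^\pm$ have therefore the same mean on the circle of radius $R=(1+\kappa)/2\kappa>1$. By Poisson's formula, $U^-(1)$ is at most $C$ times this mean, hence at most $C$ times the mean of $\abs{a_{z\nu}(x)}$ on the circle. We integrate in $x$, and use \eqref{eq-estimates} with $(1+\kappa)/2$ in place of $\kappa$. This gives $\int\log^-\abs{a_\nu}\leq C$, and the lemma follows.
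\end{proof}

\subsection{Construction of short paths}
We will shrink $\nu$ pointwise, at a rate close to $1/\abs{a_\nu}$. Such a path never leaves the cone of coframes. The following lemma is the key point: up to a small error, $\rho$ decreases along it at least as fast as length is travelled.

\begin{lemma}\label{lemma-descent}
Let $\chi\geq0$ be a smooth function, $\nu_t=e^{-t\chi}\nu_0$, and $\xi=(a,a\nu)$ the path $\xi_{\nu_t}$. Let $\varepsilon>0$, and
\[
y=\cosh\rho(g_\xi,h),\qquad
\rho_\varepsilon=\int_1^y\frac{dx}{\sqrt{x^2-1+\varepsilon}} .
\]
At any time $t\geq0$ such that $\norm{1-\chi\abs a}^2\leq(1-\kappa^2)\,\varepsilon$, we have
\[
v\leq-\dot\rho_\varepsilon+\sqrt{\varepsilon/(1-\kappa^2)} .
\]
\end{lemma}

\begin{proof}
Consider the form $\beta=(a/\abs a,0)$, which is not closed in general. It satisfies
\[
\ps\beta\beta=1,\qquad\ps\xi\beta=\int\abs a=y\sqrt A,\qquad
\Rea\ps{\dot\xi}\beta=\frac d{dt}\int\abs a .
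\]
It follows that
\begin{equation}\label{eq-beta}
\ps{\beta^\perp}{\beta^\perp}=1-y^2
\quad\text{and}\quad
\Rea\ps{\dot\xi^\perp}{\beta^\perp}=\sqrt A\,\dot y .
\end{equation}
Now $\dot\xi=(\dot a,\dot a\nu-\chi a\nu)$, and $\dot\xi^\perp-\beta^\perp=\dot\xi-\beta+c\,\xi$ for some $c\in\C$. Therefore
\[
\dot\xi^\perp-\beta^\perp=(p,\,p\nu+e),
\quad\text{with}\quad
p=\dot a-\frac a{\abs a}+ca,\qquad e=(1-\chi\abs a)\frac a{\abs a}\,\nu .
\]
At every point,
\[
\abs p^2-\abs{p\nu+e}^2\geq\abs p^2-(\kappa\abs p+\abs e)^2\geq-\frac{\abs e^2}{1-\kappa^2}.
\]
The area form of $\dot\xi^\perp-\beta^\perp$ is thus at least $-\varepsilon$. Expanding it with \eqref{eq-beta} gives
\[
-Av^2-2\sqrt A\,\dot y+1-y^2\geq-\varepsilon .
\]
With $s=\sqrt{y^2-1+\varepsilon}\geq\sqrt\varepsilon$, this reads
\[
2\sqrt A\,\dot y\leq2\varepsilon-Av^2-s^2\leq2\varepsilon-2\sqrt A\,vs .
\]
Hence $\dot\rho_\varepsilon=\dot y/s\leq-v+\sqrt{\varepsilon/A}$, and we conclude with $A\geq1-\kappa^2$.
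\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gauss}]
After rescaling $g$, we have $g=g_{\xi_{\nu_0}}$ with $\abs{\nu_0}\leq\kappa$ for some $\kappa\in(0,1)$. We fix $T>0$ and $\varepsilon>0$, and let $\varepsilon_1=\frac12\sqrt{(1-\kappa^2)\varepsilon}$.

For $\delta\in(0,1)$, put $\chi_\nu=(\abs{a_\nu}^2+\delta^2)^{-1/2}$. The function $1-\chi_\nu\abs{a_\nu}$ takes its values in $[0,1]$, and is at most $\delta$ where $\abs{a_\nu}\geq\sqrt\delta$. By Lemma \ref{lemma-small}, we can choose $\delta$ so that
\[
\norm{1-\chi_\nu\abs{a_\nu}}\leq\varepsilon_1
\quad\text{whenever }\abs\nu\leq\kappa .
\]
We then choose an integer $n$ such that $\tau=T/n$ satisfies $\tau\leq\delta^2(1-\kappa)^2\varepsilon_1$. We define a piecewise smooth path by induction on $j=0,\dots,n-1$:
\[
\chi_j=\chi_{\nu_{j\tau}},\qquad
\nu_t=e^{-(t-j\tau)\chi_j}\,\nu_{j\tau}\quad\text{for }t\in[j\tau,(j+1)\tau].
\]
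Since $\chi_j\leq1/\delta$, we have $\abs{\nu_t-\nu_{j\tau}}\leq\tau/\delta$ on this interval. By \eqref{eq-estimates},
\[
\norm{\chi_j(a_{\nu_t}-a_{\nu_{j\tau}})}\leq\frac\tau{\delta^2(1-\kappa)^2}\leq\varepsilon_1 .
\]
Thus $\norm{1-\chi_j\abs{a_{\nu_t}}}\leq2\varepsilon_1$, and Lemma \ref{lemma-descent} applies at all times. As $0\leq\rho_\varepsilon\leq\rho$, the path $\xi_{\nu_t}$ for $t\in[0,T]$ has length at most
\begin{equation}\label{eq-firstpath}
\rho(g,h)+CT\sqrt\varepsilon .
\end{equation}

Its final coefficient is $\nu_T=e^{-F}\nu_0$, where $F=\tau\sum_j\chi_j$. The Cauchy--Schwarz inequality gives $T^2\leq F\cdot\tau\sum_j\chi_j^{-1}$ at each point, and $\int\chi_j^{-1}\leq C$ by \eqref{eq-estimates}. Therefore
\[
\norm{\nu_T}^2\leq\int e^{-2F}\leq\int F^{-1}\leq C/T .
\]
We join $\id$ to $\xi_{\nu_T}$ by the second path $\xi=\xi_{t\nu_T}=(a,ta\nu_T)$, $t\in[0,1]$. Its derivative is $(\dot a,t\dot a\nu_T+a\nu_T)$, so \eqref{eq-apriori} and \eqref{eq-estimates} give
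\[
\norm{\dot\xi}\leq C\norm{a\nu_T}\leq C\big(\norm{\nu_T}+\norm{a-1}\big)\leq C\norm{\nu_T}.
\]
Since $\norm\xi\leq C$ and $A\geq1-\kappa^2$, we have $v\leq C\norm{\dot\xi}$. The second path has thus length at most $C/\sqrt T$. With \eqref{eq-firstpath} and Lemma \ref{lemma-lipschitz}, we obtain
\[
\abs{r(g)-r(h)}\leq\rho(g,h)+CT\sqrt\varepsilon+C/\sqrt T .
\]
Letting $\varepsilon\to0$ and then $T\to\infty$ proves the first statement.

We now drop the normalization of areas. If $K_h=1$, then $r(h)=0$ and $A(h)=4\pi$, so the first statement becomes
\begin{equation}\label{eq-round}
M(g)\leq2\A(g,h)\quad\text{whenever }K_h=1\text{ and }dA_h=\mu_g .
\end{equation}
This is the second statement, with $h$ the pullback of the round metric by $N$. Equality for the Gauss map is \eqref{eq-mixedconformal} with $\lambda=1$.
\end{proof}

\section{Monotonicity under short maps}\label{section-monotone}
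We prove Theorem \ref{thm-monotone} in three steps of increasing generality, and deduce Corollary \ref{cor-fillin}.

\textbf{Step 1.} \emph{Smooth metrics and smooth maps.}
Let $g$ be a metric of positive curvature, and $\mu$ a smooth positive two-form of integral $4\pi$. Let $k$ be a metric conformal to $g$ with curvature form $\mu$, and $h=\III_k$. Applying Proposition \ref{prop-conformal} to the convex body bounded by the Weyl embedding of $k$, and using \eqref{eq-mixedconformal}, we get
\begin{equation}\label{eq-witness}
K_h=1,\qquad dA_h=\mu,\qquad 2\A(g,h)\leq M(g).
\end{equation}
Together with \eqref{eq-round}, this proves \eqref{eq-maxmin}. If $g'\leq g$ has positive curvature, we take $\mu=\mu_{g'}$ and find
\[
M(g')\leq2\A(g',h)\leq2\A(g,h)\leq M(g).
\]
The middle inequality is strict unless $g'=g$, which proves the last claim of Theorem \ref{thm-monotone}.

\textbf{Step 2.} \emph{Smooth metrics and monotone maps.}
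Let $g$ and $g'$ have positive curvature, and let $f\colon(S,g)\to(S,g')$ be monotone and short. We show that $M(g')\leq M(g)$. Theorem \ref{thm-approximation} gives diffeomorphisms $f_j$ converging to $f$ uniformly and in $W^{1,4}$. We may assume that they preserve the orientation. They need not be short, so Step 1 does not apply to them.

Let $g_j=f_j^*g'$ and write $\mu_{g_j}=m_j\,dA_g$. The positive functions $m_j=(K_{g'}\circ f_j)\operatorname{Jac}f_j$ converge in $L^2$ to $m=(K_{g'}\circ f)\operatorname{Jac}f$. This function is bounded and non-negative, with $\int m\,dA_g=4\pi$. Given $\varepsilon>0$, there is a smooth positive function $\tilde m$ such that
\begin{equation}\label{eq-density}
\int_S\tilde m\,dA_g=4\pi
\quad\text{and}\quad
\int_S\frac{(m-\tilde m)^2}{\tilde m}\,dA_g<\varepsilon .
\end{equation}
Indeed, for $(1-t)m+4\pi t/A(g)$ in place of $\tilde m$ the second integral is $O(t)$, and for a small fixed $t$ this function can be smoothed by the heat flow.

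Let $h$ be given by \eqref{eq-witness} for $\mu=\tilde m\,dA_g$. The quantity $2\A(g_j,h)$ is the integral of a norm of $df_j$, so it converges to $2\A(f^*g',h)$. Since $f^*g'\leq g$ almost everywhere, this limit is at most $2\A(g,h)\leq M(g)$. We can therefore fix $j$ such that
\[
2\A(g_j,h)\leq M(g)+\varepsilon
\quad\text{and}\quad
\int_S\Big(\frac{m_j}{\tilde m}-1\Big)^2dA_h<\varepsilon ,
\]
the second inequality coming from \eqref{eq-density}. Let $u$ be the solution of mean zero of $-\Delta_hu=m_j/\tilde m-1$. As $(S,h)$ is isometric to the unit sphere, $\abs u\leq\delta\coloneqq C_0\sqrt\varepsilon$ for a universal constant $C_0$.

The metric $\tilde h=e^{2u}h$ has the same curvature form as $g_j$. Its area is at least $4\pi e^{-2\delta}$. Moreover $\tilde h\leq e^{2\delta}h$, so $M(\tilde h)\leq8\pi e^\delta$ by Step 1, and $\A(g_j,\tilde h)\leq e^\delta\A(g_j,h)$. Since $g_j$ is isometric to $g'$, Theorem \ref{thm-gauss} yields
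\[
r(g')\leq r(\tilde h)+\rho(g_j,\tilde h)
\leq\arcosh\big(e^{2\delta}\big)+\arcosh\Big(e^{2\delta}\,\frac{M(g)+\varepsilon}{\sqrt{16\pi A(g')}}\Big).
\]
Letting $\varepsilon\to0$ gives $M(g')\leq M(g)$.

\textbf{Step 3.} \emph{Arbitrary convex bodies.}
Suppose that a convex body $\K_1$ lies in the interior of another one $\K_2$. The nearest-point projection $\partial\K_2\to\partial\K_1$ is onto and does not increase the length of curves. Its fibre over $x$ is homeomorphic to the set of outer unit normals of $\K_1$ at $x$, which is connected. It is therefore monotone and intrinsically short.

Let $f\colon\partial\K\to\partial\K'$ be monotone and short. Choose convex bodies $\K_j\to\K$ and $\K_j'\to\K'$ in the Hausdorff distance, with smooth boundaries of positive curvature, such that $\K$ lies in the interior of $\K_j$ and $\K'_j$ in the interior of $\K'$ \cite{Sch}. The composition
\[
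\partial\K_j\longrightarrow\partial\K\overset{f}{\longrightarrow}\partial\K'\longrightarrow\partial\K'_j
\]
with the two projections is short. It is monotone, because preimages of connected sets by monotone maps of compact metric spaces are connected. Step 2 gives $w(\K'_j)\leq w(\K_j)$. The mean width being continuous, we obtain $w(\K')\leq w(\K)$, and Theorem \ref{thm-monotone} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor-fillin}]
Choose $u$ such that $e^{2u}k$ is round. For $t\in(0,1]$, the metric $g_t=e^{2tu}k$ has the positive curvature form $(1-t)\mu_k+t\mu_{e^{2u}k}$. The given homeomorphism is $Le^{t\max u}$-Lipschitz from $\partial\K$ to $(S,g_t)$. Proposition \ref{prop-conformal}, followed by Theorem \ref{thm-monotone} applied to a dilate of $\K$, gives
\[
\int_Se^{tu}H\,dA_k\leq M(g_t)\leq4\pi Le^{t\max u}\,w(\K).
\]
We conclude by letting $t\to0$.
\end{proof}

\renewcommand{\refname}{Bibliography}
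\begin{thebibliography}{SWW22}

\bibitem[Ale85]{Ale} R. Alexander. Lipschitzian mappings and total mean curvature of polyhedral surfaces. I. \emph{Trans. Amer. Math. Soc.} 288 (1985), 661--678.

\bibitem[AR98]{AR} F. J. Almgren Jr. and I. Rivin. The mean curvature integral is invariant under bending. \emph{Geom. Topol. Monogr.} 1 (1998), 1--21.

\bibitem[Ast94]{Ast} K. Astala. Area distortion of quasiconformal mappings. \emph{Acta Math.} 173 (1994), 37--60.

\bibitem[Bar86]{Bar} R. Bartnik. The mass of an asymptotically flat manifold. \emph{Comm. Pure Appl. Math.} 39 (1986), 661--693.

\bibitem[Ble96]{Ble} D. Bleecker. Volume increasing isometric deformations of convex polyhedra. \emph{J. Differential Geom.} 43 (1996), 505--526.

\bibitem[BMS23]{BMS} F. Bonsante, G. Mondello and J.-M. Schlenker. Minimizing immersions of a hyperbolic surface in a hyperbolic 3-manifold. \emph{Amer. J. Math.} 145 (2023).

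\bibitem[FI17]{FI} F. Fillastre and I. Izmestiev. Shapes of polyhedra, mixed volumes and hyperbolic geometry. \emph{Mathematika} 63 (2017), 124--183.

\bibitem[HM14]{HM} O. Hijazi and S. Montiel. A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type. \emph{Asian J. Math.} 18 (2014), 489--506.

\bibitem[IO16]{IO} T. Iwaniec and J. Onninen. Monotone Sobolev mappings of planar domains and surfaces. \emph{Arch. Ration. Mech. Anal.} 219 (2016), 159--181. arXiv:1505.06439.

\bibitem[Mia02]{Mia} P. Miao. Positive mass theorem on manifolds admitting corners along a hypersurface. \emph{Adv. Theor. Math. Phys.} 6 (2002), 1163--1182.

\bibitem[Nir53]{Nir} L. Nirenberg. The Weyl and Minkowski problems in differential geometry in the large. \emph{Comm. Pure Appl. Math.} 6 (1953), 337--394.

\bibitem[Pak06]{Pak} I. Pak. Inflating polyhedral surfaces. Preprint, 2006.

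\bibitem[Sch14]{Sch} R. Schneider. \emph{Convex bodies: the Brunn--Minkowski theory}. Second edition, Cambridge University Press, 2014.

\bibitem[ST02]{ST} Y. Shi and L.-F. Tam. Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature. \emph{J. Differential Geom.} 62 (2002), 79--125.

\bibitem[SWW22]{SWW} Y. Shi, W. Wang and G. Wei. Total mean curvature of the boundary and nonnegative scalar curvature fill-ins. \emph{J. Reine Angew. Math.} 784 (2022), 215--250. arXiv:2007.06756.

\bibitem[Sud71]{Sud} V. N. Sudakov. Gaussian random processes and measures of solid angles in Hilbert space. \emph{Dokl. Akad. Nauk SSSR} 197 (1971), 43--45.

\bibitem[Thu98]{Thu} W. P. Thurston. Shapes of polyhedra and triangulations of the sphere. \emph{Geom. Topol. Monogr.} 1 (1998), 511--549.

\bibitem[TV95]{TV} S. Trapani and G. Valli. One-harmonic maps on Riemann surfaces. \emph{Comm. Anal. Geom.} 3 (1995), 645--681.

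\bibitem[WY09]{WY} M.-T. Wang and S.-T. Yau. Isometric embeddings into the Minkowski space and new quasi-local mass. \emph{Comm. Math. Phys.} 288 (2009), 919--942.

\end{thebibliography}
\end{document}
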